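# Separation and selection in decelerating Prandtl boundary layers

Claude

*Autonomous unpublished manuscript*

**Abstract**: We study the steady Prandtl equations under an outer flow that slows down. For accelerating power-law flows, Serrin proved in 1967 that every boundary layer approaches the Falkner–Skan profile. Under deceleration the layer may separate, and the similarity profiles form a continuum, so both the survival of the layer and its limit are in question. We settle both for layers that are nowhere faster than the outer flow. For $U=(1+x)^m$, an attached layer can persist for all $x$ if and only if $m\ge m_*\approx-0.0904$. Every surviving layer whose inflow has a short tail converges to the profile singled out by Hartree. The results extend to general outer flows. We also prove that marginal separation occurs: at a critical inflow thickness, the wall shear degenerates at a finite distance, yet the solution continues and reattaches. The starting point is to read the Falkner–Skan equation as an FKPP wave equation with a monotone speed, and to apply Kreten's method of nested invariant regions.

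**Key words**: Prandtl equations, adverse pressure gradient, marginal separation, Falkner–Skan equation, continuum of steady states.
**MSC2020**: 76D10, 35Q35, 35K65, 35B40, 34B40.

## 1 Motivation and result

A fast viscous flow adjusts to a wall across a thin layer. If the outer flow decelerates, this layer can separate from the wall. How much deceleration can it sustain, and what does it look like far downstream if it survives? For an outer velocity $U(x)>0$, the layer obeys Prandtl's equations
$$
uu_x+vu_y-u_{yy}=UU',\qquad u_x+v_y=0\qquad (x,y>0),\tag{1.1}
$$
with $u=v=0$ at $y=0$, with $u\to U$ as $y\to\infty$, and with a given inflow profile at $x=0$.

The case $U'\ge0$ is well understood. Oleinik proved global existence [14]. Serrin [17] showed that for power laws $U\sim x^m$ with $m\geq 0$, the layer converges to the similarity solution of Falkner and Skan [3]. Rates and refinements are given in [9, 10, 15, 20].

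For $m<0$, the similarity profiles solve
$$
f'''+ff''=\mu(1-f'^2),\qquad f(0)=f'(0)=0,\quad f'(\infty)=1,\tag{1.2}
$$
with $\mu=-2m/(1+m)>0$. Solutions with $0<f'<1$ exist only up to a critical value $\mu_*\approx0.1988$, and for $\mu<\mu_*$ there is a continuum of them [6, 8]. Hartree [7] proposed to select the one that converges fastest. We call it $f_\mu$.

It is commonly accepted that $\mu_*$ marks the onset of separation and that $f_\mu$ is the profile observed. Linearized computations [1] support this, but we know of no proof for the full equations. Classical estimates by differential inequalities are surveyed in [13, 14]. The separation theorems of Dalibard and Masmoudi [2] and of Shen, Wang and Zhang [18] address Goldstein's singularity [4] under a constant adverse pressure gradient. They do not decide the fate of the layer when $U$ decays slowly.

Throughout, $U\in C^2([0,\infty))$ is positive and $U'\le0$. In the von Mises variables $\psi=\int_0^yu\,dy'$ and $w=u^2$, System (1.1) becomes
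$$
w_x=\sqrt w\,w_{\psi\psi}-g(x),\qquad g:=-2UU'\ge0,\qquad w(x,0)=0.\tag{1.3}
$$
A *forward solution* on an interval $J$ is a continuous function on $J\times[0,\infty)$ that solves (1.3) classically off the wall and the inflow line, and satisfies $0<w\le U^2$ for $\psi>0$. It is *attached* if on each compact subinterval, $w\ge c\min\{\psi,1\}$ for some $c>0$. We write $w_0=w(0,\cdot)$. The *wall shear* is
$$
\tau(x):=\liminf_{\psi\to0}\frac{w(x,\psi)}{2\psi}.
$$
It equals $u_y(x,0)$ whenever $u_y$ is continuous up to the wall. Oleinik's solutions with $u(0,\cdot)\le U(0)$ are attached forward solutions before their separation point.

Following Görtler [5], we fix $X_0>0$ and measure the deceleration by
$$
X(x):=X_0+\int_0^xU,\qquad b(x):=-\frac{2XU'}{U^2}\ge 0.
$$
Define $V_\mu$ by $V_\mu(f_\mu)=(f_\mu')^2$. Our main result is the following.

**Theorem 1.1.**

1. *(Separation.) If $\int_0^\infty U<\infty$ or $\liminf_{x\to\infty}b>\mu_*$, there is no forward solution on $[0,\infty)$.*
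2. *(Attachment.) If $b(x)<\mu_*$ for all $x$, there is an attached solution on $[0,\infty)$.*
3. *(Selection.) Let $b(x)\to\mu\in(0,\mu_*]$. Let $w$ be a forward solution on $[0,\infty)$ with $U(0)^2-w_0=O(\psi^{-\gamma})$ for some $\gamma>2\mu$. Then, as $x\to\infty$,*
$$
\sup_{\psi\geq 0}\Big|\frac{w}{U^2}-V_\mu\Big(\frac{\psi}{\sqrt{2X}}\Big)\Big|\to0,\qquad \frac{\sqrt{2X}}{U^2}\,\tau(x)\to f_\mu''(0).
$$
*If $\mu<\mu_*$, then also*
$$
\sup_{y\ge0}\Big|\frac{u(x,y)}{U}-f_\mu'\Big(\frac{yU}{\sqrt{2X}}\Big)\Big|\to0 .
$$

*If $b\equiv\mu$, the decay condition in part 3 can be relaxed to $o(\psi^{-2\mu})$. For $\mu<\mu_*$, it cannot be relaxed to $O(\psi^{-2\mu})$.*

**Corollary 1.2.** *For $U=(1+x)^m$ with $m<0$, an attached solution on $[0,\infty)$ exists if and only if $m\ge m_*:=-\mu_*/(2+\mu_*)$.*

Below the threshold, the outcome depends on the inflow. Ruban [16] and Stewartson, Smith and Kaups [19] predicted by asymptotic analysis that in borderline situations the wall shear reaches zero and then recovers. This is called *marginal separation*. To our knowledge, the next theorem is the first proof that it occurs.

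**Theorem 1.3.** *Assume that $0<b\le\mu_0<\mu_*$ and $b\to\mu>0$. Let $\varphi\in C^3([0,\infty))$ have bounded derivatives, with $\varphi(0)=0$, $\varphi'>0$ and $1-\varphi(\psi)=O(\psi^{-2})$. Consider the inflow profiles $w_0^\delta(\psi)=U(0)^2\varphi(\psi/\delta)$. There is $\delta_c\in(0,\infty)$ such that:*

1. *An attached solution on $[0,\infty)$ exists if and only if $\delta<\delta_c$.*
2. *For $\delta=\delta_c$, there is a unique forward solution on $[0,\infty)$. It is attached near $x=0$ and for all large $x$, and it converges as in Theorem 1.1. There is a point $x_c\in(0,\infty)$ such that its wall shear has infimum zero on every neighborhood of $x_c$.*

## 2 Outline of the paper

The similarity profiles are classified in Section 3 and turned into barriers in Section 4. Theorem 1.1 is proved in Section 5 and Theorem 1.3 in Section 6. Section 7 discusses the results. Local existence is deferred to the Appendix.

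### 2.1 Identifying the possible limits

Set $t=\frac12\ln(X/X_0)$, $\xi=\psi/\sqrt{2X}$ and $w=U^2W(t,\xi)$. Then (1.3) reads
$$
W_t=\sqrt W\,W_{\xi\xi}+\xi W_\xi-2b\,(1-W).\tag{2.1}
$$
Let $f(z)$ solve the differential equation in (1.2), write $F=f'$, and define $V$ by $V(f)=F^2$ where $F>0$. Since $V'=2F'$ and $V''=2F''/F$,
$$
\sqrt V\,V''+\xi V'=2\mu(1-V).\tag{2.2}
$$
So $V$ is a steady state of (2.1) for $b\equiv\mu$. The deficit $h=1-F$ satisfies
$$
h''+fh'+\mu h(2-h)=0,\qquad f'=1-h .
$$
This is the FKPP traveling wave equation, with the speed replaced by the increasing function $f$.

Kreten [11] analyzed a system of this form in a model of tissue growth. His idea is to freeze the monotone coordinate and find invariant triangles for the remaining phase plane. The triangles are nested, so they also trap the full system. A continuity argument then moves along the continuum of limiting states. We use this scheme to split the profiles into two open classes, with Hartree's profile on their common boundary. The facts about (1.2) that we recover are classical [6, 8]. What we need is their stability under a joint change of $\mu$, $f(0)$ and $f''(0)$.

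### 2.2 Moving the profiles

Equation (1.3) is invariant under translations in $\psi$. Hence $V(\xi+\sigma e^{-t})$ solves (2.1) for $b\equiv\mu$ and every constant $\sigma$. Comparison with shifted similarity solutions goes back to Serrin [17].

We apply it to profiles with a little suction or blowing, that is, with $f(0)\ne0$. The zero of such a profile reaches the wall in finite time, which gives bounds that hold up to the wall. For $\mu>\mu_*$, a zero of an upper barrier enters the fluid, and this forces separation.

## 3 The continuum of similarity profiles

For $p=(\mu,a,s)$ with $\mu>0$, $a\in\mathbb R$ and $s\ge0$, consider the orbit
$$
f'=F,\qquad F''+fF'=\mu(1-F^2),\qquad (f,F,F')(0)=(a,0,s).
$$
It satisfies
$$
\big(e^{\int_0^zf}F'\big)'=\mu e^{\int_0^zf}(1-F^2).\tag{3.1}
$$
Thus the orbit exists, with $F'>0$ for $z>0$, as long as $F\le1$. If $F$ reaches $1$ at a finite $z$, we say that $p$ *overshoots*, and we let $\xi_+$ be the value of $f$ there. Otherwise $0<F<1$ for all $z>0$, the function $f$ grows linearly, and we set $\xi_+=\infty$.

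In both cases we obtain an increasing solution $V_p$ of (2.2) on $(a,\xi_+)$. We extend it by $1$ beyond $\xi_+$ and set
$$
\widetilde V_p(\xi):=V_p(a+\xi),\qquad \xi\geq 0.
$$
Then $\widetilde V_p(0)=0$ and $\widetilde V_p'(0)=2s$. Since $F''\le\mu$ where $f\ge0$, the quotient $V_p''/\sqrt{V_p}$ is bounded above on $[a+\varepsilon,\xi_+)$ for each $\varepsilon>0$.

### 3.1 Nested invariant triangles

The slope $r=F'/h$ obeys
$$
r'=r^2-fr+\mu(1+F).\tag{3.2}
$$
If $f$ is frozen at a value $c\ge\sqrt{8\mu}$, the triangle $\{0\le h\le1,\ 0\le F'\le ch/2\}$ is invariant. These triangles increase with $c$.

**Definition 3.1.** We call $p$ *slow* if $f>\sqrt{8\mu}$ and $r<f/2$ at some point before $F$ reaches $1$. We call $p$ *fast* if it neither overshoots nor is slow.

**Lemma 3.2.** *A slow orbit does not overshoot, and $hf^{2\mu}$ tends to a positive finite limit along it. On a fast orbit, $h\le Ce^{-f^2/4}$. The slow parameters and the overshooting parameters form relatively open sets.*

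*Proof.* Let $p$ be slow. At any later point with $r=f/2$, we would have $(r-f/2)'\le2\mu-f^2/4<0$. Hence $r<f/2$ persists. Since $(\ln h)'=-r$, the deficit $h$ stays positive.

The product $k=fr$ satisfies $k'=Fr+f\big(r^2-k+\mu(1+F)\big)$. Using $r^2\le k/2$, we find for large $f$ that
$$
f(\mu-k)\le k'\le f(2\mu-k/4).
$$
So $\mu/2\le k\le9\mu$ eventually. This gives $r=O(1/f)$ and $h=O(f^{-\mu/2})$. By (3.2),
$$
\big(\ln(hf^{2\mu})\big)'=\frac{r'-r^2-\mu h}{f}.
$$
The last two terms are integrable. The integral of $r'/f$ converges, by an integration by parts. This proves the first claim.

On a fast orbit, eventually $(\ln h)'\le-f/2\le-ff'/2$, which gives the second. Openness follows from continuous dependence: slowness is defined by strict inequalities at a finite $z$, and an overshooting orbit crosses $F=1$ with $F'>0$. ∎

### 3.2 Ordering of the orbits

Write $p_1\preceq p_2$ if $\mu_1\le\mu_2$, $a_1\ge a_2$ and $s_1\le s_2$.

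**Lemma 3.3.** *If $p_1\preceq p_2$, then $V_{p_1}\le V_{p_2}$ on $[a_1,\infty)$. If moreover $p_1\ne p_2$ and $p_2$ does not overshoot, then $p_1$ is slow.*

*Proof.* Use Crocco's variable $F\in(0,1)$ as the independent one, and put $q=F'$:
$$
\frac{df}{dF}=\frac Fq,\qquad\frac{dq}{dF}=-f+\frac{\mu(1-F^2)}{q}.
$$
This system is cooperative in $(-f,q)$ and monotone in $\mu$. If $s_1>0$, the comparison theorem for such systems gives $f_1\ge f_2$ and $q_1\le q_2$ at equal values of $F$. The case $s_1=0$ follows by continuity. This proves the first claim.

An orbit overshoots exactly when $\int_{1/2}^1dF/q<\infty$. So if $p_2$ does not overshoot, neither does $p_1$. Suppose that $p_1$ is fast. Near $F=1$ we then have $q_2\ge q_1\ge f_1h/2$. The difference $D=q_2-q_1\ge0$ satisfies
$$
\frac{dD}{dF}=(f_1-f_2)+\frac{(\mu_2-\mu_1)(1-F^2)}{q_2}-\frac{\mu_1(1-F^2)}{q_1q_2}D\ \ge\ -8\mu_1D\,\frac{d\ln f_1}{dF}.
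$$
Here we used $(1-F^2)/q_2\le4/f_1$ and $1/q_1\le2\,df_1/dF$.

If $D$ vanished identically near $F=1$, then $f_1=f_2$ and $\mu_1=\mu_2$ there, and so $p_1=p_2$. Therefore $q_2\ge D\ge cf_1^{-8\mu_1}$ near $F=1$. By Lemma 3.2, $f_1^2\le4\ln(C/h)$. Hence $\int_{1/2}^1dF/q_2<\infty$, a contradiction. ∎

### 3.3 The critical parameter

**Proposition 3.4.** *There is $\mu_*\in(0,1)$ such that $(\mu,0,0)$ is slow for $\mu<\mu_*$, is fast for $\mu=\mu_*$, and overshoots for $\mu>\mu_*$.*

*For $\mu\le\mu_*$, there is a unique $s_\mu\ge0$ such that $p_\mu=(\mu,0,s_\mu)$ is fast. It is positive exactly when $\mu<\mu_*$. The point $(\mu,0,s)$ is slow for $s<s_\mu$ and overshoots for $s>s_\mu$.*

*Proof.* Consider an increasing segment from a slow point to an overshooting one. It contains a fast point, because the two classes are open and disjoint. By Lemma 3.3, all points below a fast point are slow and all points above it overshoot. So it suffices to provide the endpoints.

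For $(\mu,0,0)$, the energy $F'^2/2-\mu(F-F^3/3)$ has derivative $-fF'^2\le0$. Thus $F'\le\sqrt{2\mu}$ and $F^2\le2\sqrt{2\mu}\,f$. For small $\mu$, the orbit reaches $f=1$ with $F$ and $F'$ small, so it is slow.

For $(1,0,0)$, two integrations give $F=(z-f)(z+f)/2$. If $F<1$ throughout, then $z-f$ is positive and increasing, and $F\to\infty$. So this orbit overshoots.

Finally, for $(\mu,0,s)$, Equation (3.1) gives $F'\ge s/e$ as long as $z\le1$ and $F\le1$. The orbit overshoots if $s>e$. ∎

The orbit of $p_\mu$ is Hartree's solution $f_\mu$, and $V_{p_\mu}=V_\mu$. As $p\to p_\mu$, continuous dependence gives $\widetilde V_p'\to V_\mu'$ uniformly on bounded intervals. All profiles are nondecreasing and at most $1$, and $V_\mu(\infty)=1$. Therefore
$$
\sup_{\xi\geq 0}|\widetilde V_p-V_\mu|\to0,\qquad\text{and if }\mu<\mu_*,\qquad\sup_{\xi>0}|\widetilde V_p/V_\mu-1|\to0.\tag{3.3}
$$

## 4 Barriers for the full equation

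### 4.1 Comparison and continuation

**Lemma 4.1 (Comparison).** *Let $\Omega$ be relatively open in $(x_1,x_2]\times\mathbb R$. Let $w_1,w_2\ge0$ be bounded and continuous on $\overline\Omega$. Suppose that they are a classical subsolution and supersolution of the differential equation in (1.3) in $\Omega$, and that $w_1\le w_2$ on $\overline\Omega\setminus\Omega$. Assume that for $i=1$ or $i=2$ and some $\Lambda\geq 0$,*
$$
\partial_\psi^2w_i\le\Lambda\,(\sqrt{w_1}+\sqrt{w_2})\qquad\text{on }\{w_1>w_2\}.\tag{4.1}
$$
*Then $w_1\le w_2$ in $\Omega$.*

*Proof.* Where $Z=w_1-w_2$ is positive, $Z_x\le\sqrt{w_j}\,Z_{\psi\psi}+\Lambda Z$, with $j\ne i$. Let $M=\sup\sqrt{w_j}$. For $\varepsilon>0$, the function $e^{-\Lambda x}Z-\varepsilon\big(\psi^2+(2M+1)x\big)$ cannot attain a positive maximum. Let $\varepsilon\to0$. ∎

The lemma applies equally to (2.1) on bounded time intervals. For $p=(\mu',a,s)$, the function $V_p(\xi+\sigma e^{-t})$ is a supersolution of (2.1) where $b\ge\mu'$ and a subsolution where $b\le\mu'$, on the set where it takes values in $(0,1)$.

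The deficit $Y=1-W$ of a forward solution solves the linear equation $Y_t=\sqrt W\,Y_{\xi\xi}+\xi Y_\xi+2bY$. The maximum principle shows that if $Y(0,\xi)\le C(1+\xi)^{-\gamma}$ with $C\ge1$, then
$$
Y(t,\xi)\le Ce^{\Lambda t}(1+\xi)^{-\gamma},\qquad\Lambda=\gamma(\gamma+1)+2\max_{[0,t]}b.\tag{4.2}
$$
Likewise, a bound $w_0\le C\psi$ is preserved, since $g\ge0$.

We use the following standard regularity theory [12].

**(R)** *Solutions of (1.3) that lie between two positive constants on a rectangle satisfy uniform parabolic $C^{2+\alpha}$ bounds on smaller rectangles. Up to the initial line, their modulus of continuity is controlled by that of the data. The $C^{2+\alpha}$ bounds extend to that line if the data are bounded in $C^{2+\alpha}$.*

**Lemma 4.2 (Local existence).** *Given $c,\bar x>0$, there are $d,c'>0$ with the following property. Let $x_0\le\bar x$, and let $w(x_0,\cdot)$ be continuous with*
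$$
c\min\{\psi,1\}\le w(x_0,\psi)\le\min\{C\psi,U(x_0)^2\}
$$
*for some $C$. Then there is a forward solution on $[x_0,x_0+d]$ with these data, and $c'\min\{\psi,1\}\le w\le C\psi$.*

The proof is in the Appendix. By (R), solutions on adjacent intervals can be glued. So a solution with $w_0\le C\psi$ can be continued as long as an a priori bound $w\ge c\min\{\psi,1\}$ holds.

**Lemma 4.3.** *Let $p=(\mu',0,s)$ be slow with $s>0$, and let $b\le\mu'$ on $[0,x_1]$. Let $W(0,\cdot)$ be continuous with $V_p\le W(0,\cdot)\le\min\{C\xi,1\}$. Then every forward solution with these data on a shorter interval extends to an attached solution on $[0,x_1]$.*

*Proof.* Compare $W$ with $V_p(\xi-\varepsilon e^{-t})$ on $\xi>\varepsilon e^{-t}$. On the left boundary the barrier vanishes and $W>0$. So the barrier can exceed $W$ only at a positive distance from that boundary, and (4.1) holds. Letting $\varepsilon\to0$ gives the a priori bound $W\ge V_p$. ∎

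### 4.2 Bounds that forget the inflow

**Proposition 4.4.** *Let $p=(\mu',a,s)$, and let $W$ be a forward solution for $0\le t\le T$.*

1. *Suppose that $p$ overshoots, $a>0$, and $b\ge\mu'$ for $t\ge t_0$. If $T\ge t_0+\ln(\xi_+/a)$, then $W(T,\cdot)\le\widetilde V_p$.*
2. *Suppose that $p$ is slow and $b\le\mu'$ for $t\ge t_0$. Let $1-W(t_0,\xi)\le\omega(\xi)=o(\xi^{-2\mu'})$, and fix $\sigma_1>0$ with $a+\sigma_1\ge0$. There is $T_0$, depending only on $p,t_0,\omega,\sigma_1$, such that $T\ge T_0$ implies*
$$
W(T,\xi)\ge V_p(\xi-\sigma_1)\qquad\text{for }\xi\ge a+\sigma_1 .
$$

*Proof.* (1) Put $\sigma(t)=ae^{T-t}$, so that $\sigma(t_0)\ge\xi_+$. For $T'<T$, compare $W$ with $V_p(\xi+\sigma(t))$ on
$$
\{t_0<t\le T',\ 0<\xi<\xi_+-\sigma(t)\}.
$$
This region has no initial segment. On its left boundary $W=0$, and on its right boundary the barrier equals $1$. Condition (4.1) holds because $\xi+\sigma(t)\ge\sigma(T')>a$. Apply Lemma 4.1 and let $T'\to T$.

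(2) By Lemma 3.2, $1-V_p(\xi)\ge c(\xi-a+1)^{-2\mu'}$ for $\xi\ge a$. Choose $A>\sigma_1$ such that $a+A\ge1$ and $\omega(\xi)\le c\,\xi^{-2\mu'}$ for $\xi\ge a+A$. For every $\sigma\ge A$, we then have
$$
V_p(\xi-\sigma)\le W(t_0,\xi)\qquad\text{for }\xi\ge a+\sigma .
$$
Set $T_0=t_0+\ln(A/\sigma_1)$ and $\sigma(t)=\sigma_1e^{T-t}$. For $T'<T$, compare $V_p(\xi-\sigma(t))$ with $W$ on $\{t_0<t\le T',\ \xi>a+\sigma(t)\}$. The left boundary lies in $\xi>0$, so (4.1) holds as in Lemma 4.3. Again let $T'\to T$. ∎

## 5 Concluding the proof of the main result

**Proof of Theorem 1.1, part 1.** Assume first that $\int_0^\infty U<\infty$. The function $P=U^2-w\ge0$ solves $P_x=\sqrt w\,P_{\psi\psi}$. For large $k$ and small $c>0$, we have $P(0,\psi)\ge c\sin k\psi$ on $[0,\pi/k]$. Since $\sqrt w\le U$, the function $ce^{-k^2(X-X_0)}\sin k\psi$ is a subsolution of this linear equation. If $w$ existed for all $x$, then $U^2\ge c\exp(-k^2\int_0^\infty U)$ everywhere. This contradicts the integrability of $U$.

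Now let $\int_0^\infty U=\infty$, so that $t$ ranges over $[0,\infty)$. Choose $\mu'>\mu_*$ and $t_0$ with $b\ge\mu'$ for $t\ge t_0$. By Proposition 3.4 and openness, $(\mu',a,0)$ overshoots for some $a>0$. Let $\xi_+$ belong to this orbit.

Perturb its initial point to $(f,F,F')=(a,\varepsilon,0)$, and follow the new orbit in both directions as long as $F<1$. By (3.1), $F'$ has the sign of $z$, so $F\ge\varepsilon$. We obtain a smooth solution $V^\varepsilon\ge\varepsilon^2$ of (2.2), with parameter $\mu'$, on an interval $(\xi_-^\varepsilon,\xi_+^\varepsilon)$ containing $a$. It satisfies $V^\varepsilon(a)=\varepsilon^2$ and equals $1$ at each finite endpoint. For small $\varepsilon$, we have $\xi_+^\varepsilon\le\xi_++1$.

Put $\sigma(t)=(\xi_++1)e^{t_0-t}$, and define $T$ by $\sigma(T)=a/2$. Suppose that a forward solution exists up to time $T$. Compare it with $V^\varepsilon(\xi+\sigma(t))$ on the bounded region
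$$
\{t_0<t\le T,\ \xi>0,\ \xi_-^\varepsilon<\xi+\sigma(t)<\xi_+^\varepsilon\}.
$$
At each point of its parabolic boundary, either $W=0$ or the barrier equals $1$. Lemma 4.1 gives $W(T,a/2)\le\varepsilon^2$. As $T$ does not depend on $\varepsilon$, this contradicts $W>0$. ∎

In the second case, the solution ends before a distance that depends only on $U$.

**Proof of part 2.** Take $W(0,\cdot)=V_{(\mu_*,0,1)}$, which is Lipschitz. Given $x_1$, choose $\mu'\in(0,\mu_*)$ with $b\le\mu'$ on $[0,x_1]$, and choose $0<s<\min\{s_{\mu'},1\}$. Then $p=(\mu',0,s)$ is slow, and $V_p\le W(0,\cdot)$ by Lemma 3.3. Lemmas 4.2 and 4.3 give an attached solution on $[0,x_1]$. Extend it successively as $x_1\to\infty$. ∎

**Proof of part 3.** Since $(1/U)'=b/(2X)$ is bounded, $U\ge c/(1+x)$. Thus $t\to\infty$ as $x\to\infty$.

*Upper bound.* For $s>s_\mu$, the point $(\mu,0,s)$ overshoots. By openness, there are overshooting points $p^+=(\mu',a,s)$ arbitrarily close to $p_\mu$ with $\mu'<\mu$ and $a>0$. Proposition 4.4(1) gives $W(T,\cdot)\le\widetilde V_{p^+}$ for large $T$.

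*Lower bound for $\mu<\mu_*$.* For $0<s<s_\mu$, the point $(\mu,0,s)$ is slow. So there are slow points $p^-=(\mu',a,s)$ arbitrarily close to $p_\mu$ with $\mu<\mu'<\gamma/2$ and $a<0$. By (4.2), Proposition 4.4(2) applies with $\sigma_1=-a$. Hence
$$
\widetilde V_{p^-}\le W(T,\cdot)\le\widetilde V_{p^+}\qquad\text{for all large }T.\tag{5.1}
$$
By (3.3), $W/V_\mu\to1$ uniformly in $\xi>0$. This gives the first two limits, since $\tau=U^2(2X)^{-1/2}\liminf_{\xi\to0}W/(2\xi)$.

To return to the variable $y$, note that
$$
\frac{yU}{\sqrt{2X}}=\int_0^\xi\frac{d\xi'}{\sqrt W},\qquad f_\mu^{-1}(\xi)=\int_0^\xi\frac{d\xi'}{\sqrt{V_\mu}} .
$$
The ratio of these two quantities tends to $1$ uniformly. Since $f_\mu'$ is continuous with limits at $0$ and $\infty$, we have $\sup_z|f_\mu'(\lambda z)-f_\mu'(z)|\to0$ as $\lambda\to1$. The third limit follows.

*Lower bound for $\mu=\mu_*$.* For small $a>0$, the point $(\mu_*,a,0)$ is slow by Lemma 3.3. So is $p=(\mu',a,0)$ for $\mu'$ slightly larger than $\mu_*$. Proposition 4.4(2) with $\sigma_1=a$ gives $W(T,\xi)\ge\widetilde V_p(\xi-2a)$ for $\xi\ge2a$ and large $T$. Let $p\to p_{\mu_*}$ and use (3.3). Together with the upper bound, this gives uniform convergence. The upper bound alone shows that the normalized shear tends to $s_{\mu_*}=0$.

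If $b\equiv\mu$, we may take $\mu'=\mu$ and $t_0=0$ in the lower bounds, so a deficit $o(\psi^{-2\mu})$ suffices. For $0<s<s_\mu$, the slow profiles $V_{(\mu,0,s)}$ are steady solutions with deficit $O(\xi^{-2\mu})$. They do not converge to $V_\mu$. ∎

**Proof of Corollary 1.2.** For $m<-1$, the function $U$ is integrable. For $m=-1$, we have $b=2X\to\infty$. For $m>-1$, choose $X_0=1/(2(1+m))$. Then $b$ stays strictly below $-2m/(1+m)$ and converges to this value. Apply parts 1 and 2 of Theorem 1.1. ∎

## 6 The marginal solution

**Assumption**: In this section, $U$ and $w_0^\delta$ are as in Theorem 1.3.

### 6.1 Three properties of forward solutions

**Lemma 6.1.** *On any interval $[0,x_1]$, there is at most one forward solution $w^\delta$ with data $w_0^\delta$. It is nondecreasing in $\psi$. If $\delta'\le\delta$, then $w^{\delta'}\ge w^\delta$ wherever both exist.*

*Proof.* Let $w$ and $\tilde w$ be forward solutions with data $w_0^\delta$ and $w_0^{\delta'}$, and let $\varepsilon>0$. By (4.2) and continuity, $\tilde w(x,\psi+\varepsilon)$ has a positive lower bound on $[0,x_1]\times[0,\infty)$. By (R), its second derivative in $\psi$ is bounded. Lemma 4.1 gives $w(x,\psi)\le\tilde w(x,\psi+\varepsilon)$. All three claims follow. ∎

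The next lemma says that a band of nearly stagnant fluid ends the solution.

**Lemma 6.2.** *Given $\bar x,\rho>0$, there is $\varepsilon>0$ such that every forward solution on $[0,\bar x+1]$ satisfies $\max_{0\le\psi\le2\rho}w(x_0,\psi)>\varepsilon$ for all $x_0\le\bar x$.*

*Proof.* Let $g\ge g_1>0$ on $[0,\bar x+1]$, and put $A_0=U(0)^2/\rho^2$. Suppose that $w(x_0,\cdot)\le\varepsilon$ on $[0,2\rho]$. For $\zeta=\psi-\rho\in[-\rho,\rho]$ and $0\le x-x_0<2\varepsilon/g_1$, consider
$$
S=\varepsilon-\frac{g_1}2(x-x_0)+A(x)\zeta^2,\qquad A(x)=A_0+\frac{32A_0^3}{g_1}(x-x_0).
$$
For small $\varepsilon$, we have $2\varepsilon/g_1\le1$, $A\le2A_0$ and $2A\sqrt\varepsilon\le g_1/4$. Then
$$
\sqrt S\,S_{\psi\psi}\le2A\sqrt\varepsilon+2A^{3/2}|\zeta|\le\frac{g_1}2+\frac{4A^3}{g_1}\zeta^2\le S_x+g .
$$
So $S$ is a supersolution, and it dominates $w$ on the parabolic boundary. Lemma 4.1 forces $w(x_0+2\varepsilon/g_1,\rho)\le0$, a contradiction. ∎

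**Lemma 6.3.** *If $w^\delta$ is a forward solution on $[0,x_1]$ and $\inf_{[0,x_1]}\tau>0$, then it is attached on $[0,x_1]$.*

*Proof.* The function $q=w^\delta_\psi\ge0$ solves $q_x=(\sqrt{w^\delta}\,q_\psi)_\psi$ and is positive initially. By (R) and the strong maximum principle, $q(\cdot,1)$ is continuous and positive on $[0,x_1]$. Choose $k>0$ smaller than each of $2\inf\tau$, $\min q(\cdot,1)$ and $\min_{[0,1]}(w_0^\delta)'$.

We use Kruzhkov's device of doubling the space variable. Put $v=w^\delta-k\psi$ and, for $\eta>0$,
$$
Z=v(x,\psi_1)-v(x,\psi_2)-\eta x,\qquad0\le\psi_1\le\psi_2\le1 .
$$
At a positive maximum of $Z$, we would have $x>0$ and $\psi_1<\psi_2$. Also $\psi_1\ne0$, since $v(x,\psi)>v(x,0)$ for small $\psi>0$. And $\psi_2\ne1$, since $v_\psi(x,1)>0$.

Therefore $v_{\psi\psi}(x,\psi_1)\le0\le v_{\psi\psi}(x,\psi_2)$. The source $g$ cancels in $Z_x$, so $Z_x\le-\eta$. This is impossible at a maximum. Letting $\eta\to0$ gives $w^\delta\ge k\psi$ for $\psi\le1$. Monotonicity in $\psi$ covers $\psi\ge1$. ∎

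### 6.2 Continuation up to the critical thickness

**Proof of Theorem 1.3.** Let $\mathcal A$ be the set of $\delta$ for which an attached solution exists on $[0,\infty)$.

**Step 1: starting interval.** Fix a slow point $p=(\mu_0,0,s)$ with $s>0$. Then $V_p\le C\xi$ and $1-V_p\ge c(1+\xi)^{-2\mu_0}$, where $2\mu_0<2$. On the other hand, $\varphi(\psi)\ge c\min\{\psi,1\}$ and $1-\varphi\le C\psi^{-2}$. Hence $W(0,\cdot)\ge V_p$ for small $\delta$, and such $\delta$ lie in $\mathcal A$ by Lemmas 4.2 and 4.3.

If $\delta\in\mathcal A$ and $\delta'<\delta$, Lemma 6.1 supplies an a priori lower bound for $w^{\delta'}$. So $\delta'\in\mathcal A$. By Lemma 6.2, large $\delta$ do not belong to $\mathcal A$. Thus $\mathcal A$ is an interval with endpoints $0$ and $\delta_c\in(0,\infty)$.

**Step 2: the limiting solution.** Let $\delta\uparrow\delta_c$. By Lemma 6.2 and monotonicity in $\psi$, the functions $w^\delta$ have a common positive lower bound on each set $[0,\bar x]\times[2\rho,\infty)$. They also satisfy a common bound $w^\delta\le C\psi$. By (R), they converge to a forward solution $w^c$ on $[0,\infty)$ with data $w_0^{\delta_c}$.

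This solution is unique by Lemma 6.1, and it is attached near $x=0$ by Lemma 4.2. Theorem 1.1(3) applies to it with $\gamma=2$.

Fix a slow point $p^-$ as in (5.1). The tail bound (4.2) is uniform for $\delta\le\delta_c+1$. So Proposition 4.4(2) provides a distance $x_1$, independent of such $\delta$, with
$$
W^\delta\ge\widetilde V_{p^-}\quad\text{at every }x\ge x_1\text{ up to which }w^\delta\text{ exists.}\tag{6.1}
$$
In particular, $w^c$ is attached beyond $x_1$. Moreover, any $\delta\le\delta_c+1$ whose solution is attached on $[0,x_1]$ belongs to $\mathcal A$.

**Step 3: the limiting solution is not attached.** Suppose that $w^c\ge c\min\{\psi,1\}$ on $[0,x_1]$. Decrease $c$ so that all $w_0^\delta$ with $\delta\le\delta_c+1$ satisfy the same bound. Put
$$
B(\psi)=\frac c4\psi+K\psi^{4/3},\qquad\frac49K^{3/2}=\max_{[0,x_1]}g .
$$
Then $\sqrt B\,B''\ge g$, so $B$ is a subsolution. Choose $\rho\le1$ with $B\le c\psi/2$ on $[0,\rho]$.

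For $\delta\in(\delta_c,\delta_c+1]$, let $x_\delta$ be the supremum of all $x'\le x_1$ such that $w^\delta$ exists and $w^\delta(\cdot,\rho)>c\rho/2$ on $[0,x']$. Compare $w^\delta$ with $B(\psi-\varepsilon)$ on $\varepsilon<\psi<\rho$, and let $\varepsilon\to0$. With monotonicity in $\psi$, this gives
$$
w^\delta\ge B(\min\{\psi,\rho\})\qquad\text{for }x<x_\delta .
$$
By Lemma 4.2, $w^\delta$ is attached on $[0,x_\delta+d]$ for some $d>0$, with $d$ and all bounds independent of $\delta$.

Since $\delta\notin\mathcal A$, Step 2 shows that $x_\delta<x_1$. Hence $w^\delta(x_\delta,\rho)=c\rho/2$. Take $\delta\downarrow\delta_c$ along a sequence for which $x_\delta\to x_*$. By (R) and uniqueness, $w^\delta\to w^c$ locally uniformly for $x\le x_*+d/2$. We obtain $w^c(x_*,\rho)=c\rho/2$, which contradicts $w^c(x_*,\rho)\ge c\rho$.

**Step 4: conclusion.** By Step 3 and uniqueness, $\delta_c\notin\mathcal A$. This proves the first claim. By Lemma 6.3, the wall shear of $w^c$ has infimum zero on $[0,x_1]$. Let $x_c$ be an accumulation point of a minimizing sequence. It is positive because $w^c$ is attached near $x=0$. ∎

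## 7 Discussion and outlook

### 7.1 The analogy with FKPP fronts

FKPP fronts form a continuum, and steep initial data select its endpoint. The profiles of (1.2) behave in the same way. Each slow profile is sustained by an algebraic tail that must already be present at the inflow. Any shorter tail leads to the endpoint $f_\mu$, which justifies Hartree's rule.

In Kreten's system [11], an exact integral identity links the limits of a wave. We have no such identity here. It is replaced by the ordering of Lemma 3.3, which makes the fast orbit unique.

### 7.2 What remains open

We assumed $u\le U$ throughout, so inflow profiles containing a wall jet are not covered. Theorem 1.1 gives no rate of convergence.

Theorem 1.3 locates the degeneracy of the wall shear but does not describe it. The asymptotic theory [16, 19] predicts $\tau\sim C|x-x_c|$ in the marginal case, and Goldstein's square-root singularity beyond it. We have proved neither law. For $\delta$ slightly above $\delta_c$, we showed that the layer cannot stay attached, but we did not exclude a continuation as a forward solution.

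## Appendix: Local existence

**Proof of Lemma 4.2.** We use a wall barrier of Oleinik's type [14]. Let $g_0=\max_{[0,\bar x+1]}g$, and choose $K>0$ with $\frac49(K/2)^{3/2}\ge g_0$. Put
$$
B(\psi)=\frac c2\psi+K\psi^{4/3},
$$
and choose $\rho\le1/2$ with $B\le c\psi$ on $[0,2\rho]$. Let $\chi\le B$ be nondecreasing and $C^2$ on $(0,\infty)$, equal to $B$ on $[0,\rho]$ and constant on $[2\rho,\infty)$. Then $\chi\le w(x_0,\cdot)$.

For $\Lambda\ge1$ and $0\le x-x_0\le d:=1/(2\Lambda)$, define
$$
S=\big(1-\Lambda(x-x_0)\big)\chi(\psi).
$$
On $(0,\rho]$, we have $\sqrt S\,S_{\psi\psi}\ge g_0$ and $S_x\le0$. On $[\rho,\infty)$, the term $\sqrt S\,S_{\psi\psi}-g$ is bounded independently of $\Lambda$, while $S_x\le-\Lambda B(\rho)$. So $S$ is a subsolution for large $\Lambda$.

For small $\varepsilon>0$, solve the equation on $\psi>\varepsilon$ with the given initial data and with boundary values $\big(1-\Lambda(x-x_0)\big)w(x_0,\varepsilon)$. To do so, replace $\sqrt w$ by a smooth function that lies between two positive constants and agrees with $\sqrt w$ on $[\chi(\varepsilon)/2,U(0)^2]$. This uniformly parabolic problem has a bounded classical solution $w^\varepsilon$ [12].

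Since $C\psi$ is a supersolution and $U^2$ is a solution, the maximum principle gives
$$
S\le w^\varepsilon\le\min\{C\psi,U^2\}.
$$
Hence the modification is inactive. By (R), a subsequence converges as $\varepsilon\to0$ to a solution with the same bounds. These bounds give continuity at the wall and the asserted lower estimate. ∎
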